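\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\begin{center}
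{\Large\bf Universality of the conformal large deviation function\\[1mm] in Heisenberg spin chains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.6cm}
We determine the large-time statistics of the energy exchanged between two halves of an antiferromagnetic Heisenberg chain that are prepared at different temperatures and then joined. We do the same for the integrable antiferromagnets of arbitrary spin $k/2$. At all temperatures, the large deviation function of the two-time measurement protocol exists on the whole real line and is given by the variational principle of ballistic macroscopic fluctuation theory. When the temperatures are sent to zero after the infinite-time limit, it converges to the function that Bernard and Doyon obtained in conformal field theory, with central charge $3k/(k+2)$. The large-time and low-energy limits can thus be exchanged, at the level of exponentially rare events, in infinitely many universality classes. The proofs assume neither local equilibrium nor the string hypothesis. The main step shows that the energies measured at the two times may be treated as commuting variables on the exponential scale.

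\section{Introduction}

When two long quantum chains at inverse temperatures $\beta_l$ and $\beta_r$ are joined, the energy $\Delta_tE$ that has crossed the junction at time $t$ is a random variable. Bernard and Doyon \cite{BD11,BD} computed its statistics in conformal field theory (CFT). They found that $t^{-1}\log\langle e^{\lambda\Delta_tE}\rangle$ tends to
\begin{equation}\label{Fcft}
F_{\rm cft}(\lambda;\beta_l,\beta_r)=\frac{\pi c}{12}\Big(\frac1{\beta_l-\lambda}-\frac1{\beta_l}+\frac1{\beta_r+\lambda}-\frac1{\beta_r}\Big),
\end{equation}
where $c$ is the central charge and our $\lambda$ is their $i\lambda$. As they do, we call this limit the large deviation function.

The interest of \eqref{Fcft} is that it should describe actual critical chains at low temperature. This does not follow from the CFT computation, in which the low-energy limit is taken first. At a small fixed temperature, the interactions that CFT discards act for an arbitrarily long time, and in a generic chain they are expected to destroy ballistic transport. In \cite[Section 5.2]{BD} the exchange of the large-time and low-energy limits is identified as the missing step, and is expected to be valid for integrable chains.

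Large deviation functions for heat transfer are known for chains of free bosons and free fermions \cite{SD,JOPP,DVBD}, and have been analysed further within CFT \cite{GK}. For interacting chains, the conformal value of the mean current is supported by simulations \cite{KIM,Beck}. It was also derived in \cite{BP} from generalized hydrodynamics \cite{CDY,BCDF}, which rests on a postulate of local equilibrium. Fluctuations have been predicted on a similar basis \cite{MBHD}. In particular, ballistic macroscopic fluctuation theory \cite{BMFT} postulates that a rare transfer is produced by a rare initial profile which then follows the Euler equations. On the mathematical side, Euler limits have been proved for hard rods \cite{BDS}, the box-ball system \cite{CS} and the Toda lattice \cite{AN}, and routes to the quantum problem are discussed in \cite{DH}. An Euler limit is a law of large numbers, however. It does not control events of probability $e^{-Ct}$, nor the effect of the first quantum measurement on such events.

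We prove the variational principle of \cite{BMFT} for the energy transfer, and deduce \eqref{Fcft} in the physical order of limits. This is done for the spin-$\frac12$ Heisenberg chain and for its integrable relatives of spin $k/2$ \cite{Takh,Bab}. Their low-energy theories are believed to be the $SU(2)_k$ Wess--Zumino--Witten models \cite{Aff}, so the result tests the dependence of \eqref{Fcft} on $c$ beyond free theories.

Several ingredients come from earlier work. Our charges are a version of the quasi-local charges of \cite{IMP}, and we read hole densities from them by the string-charge duality of \cite{IQDB}. We write the Euler equation in the free coordinates of \cite{DSY} and in the fixed-point form of \cite{HD}. The derivation of thermodynamic Bethe ansatz equations from fusion relations follows \cite{Klu,Suz}, and their low-temperature analysis is the dilogarithm argument of \cite{KR}. We prove each of these in the form that we need.

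Section \ref{sres} states the results and Section \ref{sheur} explains the idea. Section \ref{salg} sets up the algebraic framework, and Section \ref{seuler} obtains the Euler evolution as an identity in operator norm. The large deviation function is computed in Section \ref{sld} and its low-temperature limit in Section \ref{suni}.

\section{Overview of results}\label{sres}

Let $V_j$ be the representation of $SU(2)$ of spin $j/2$. In a product of two such spaces, $\Pi_J$ is the projector on total spin $J$. Fix $k\geq1$, put $V_k$ on every site, and let sites $x,x+1$ interact through
\[
h_x=-\sum_{J=0}^{k-1}\Big(\frac1{J+1}+\dots+\frac1k\Big)\Pi_J .
\]
For $k=1$ this is $\mathbf S_x\cdot\mathbf S_{x+1}-\frac14$. On the sites $-R\leq x<R$, let $H_l$ and $H_r$ be the hamiltonians of the open halves $x<0$ and $x\geq0$. The joined chain has hamiltonian $H=H_l+H_r+h_{-1}$ and dynamics $\tau_t=e^{itH}(\cdot)e^{-itH}$. The initial density matrix is $\varrho\propto e^{-\beta_lH_l-\beta_rH_r}$. One measures $E=\frac12(H_r-H_l)$ at times $0$ and $t$, and $\Delta_tE$ is the difference of the outcomes. Since $E$ commutes with $\varrho$,
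\[
\cZ_t(\lambda):=\langle e^{\lambda\Delta_tE}\rangle=\Tr\big(\varrho\,e^{-\lambda E}e^{\lambda\tau_t(E)}\big).
\]
Limits $t\to\infty$ are taken with an arbitrary $R=R(t)$ such that $R/t\to\infty$. This covers the case in which $R\to\infty$ is taken first.

\begin{theo}\label{tmain}
For all $\beta_l,\beta_r>0$ and $\lambda\in\R$ the limit
$F(\lambda;\beta_l,\beta_r)=\lim_{t\to\infty}t^{-1}\log\cZ_t(\lambda)$
exists, and it is invariant under $\lambda\mapsto\beta_l-\beta_r-\lambda$. For $b_l,b_r>0$ and $-b_r<\mu<b_l$,
\begin{equation}\label{univ}
\lim_{T\to0}\frac1T\,F\Big(\frac\mu T;\frac{b_l}T,\frac{b_r}T\Big)=F_{\rm cft}(\mu;b_l,b_r),\qquad c=\frac{3k}{k+2}.
\end{equation}
For all other real $\mu$ the limit in \eqref{univ} is $+\infty$.
\end{theo}

\begin{coro}\label{cldp}
Let $\beta_{l,r}=b_{l,r}/T$ and $I_{\rm cft}(q)=\sup_{-b_r<\mu<b_l}\big(\mu q-F_{\rm cft}(\mu;b_l,b_r)\big)$. For every open interval $U$,
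\[
\lim_{T\to0}\ \limsup_{t\to\infty}\frac1{tT}\log{\rm Prob}\Big(\frac{\Delta_tE}{tT^2}\in U\Big)=-\inf_UI_{\rm cft},
\]
and the same holds with $\liminf$ in place of $\limsup$.
\end{coro}

We now describe $F$ at arbitrary temperatures. Put
\[
s(u)=\frac1{2\cosh\pi u},\qquad v=\frac\pi2,\qquad (\sS N)_j=s*(N_{j-1}+N_{j+1}),
\]
for sequences $(N_j)_{j\geq1}$ of functions of the rapidity $u\in\R$, with $N_0=0$. A \emph{density} is a sequence $\rho$ such that
\begin{equation}\label{dens}
0\leq\rho_j\leq\delta_{jk}\,s+(\sS\rho)_j,\qquad \int\rho_j\leq k .
\end{equation}
In Bethe ansatz language, $\rho_j$ is the density of holes of $j$-strings, and $e(\rho)=\pi\int s\rho_k$ is the energy per site above the ground state. In Section \ref{smacro} we attach a density $\rho^\nu$ to every translation-invariant state $\nu$. Let $\fs(\rho)$ be the largest entropy per site of a state with $\rho^\nu=\rho$, or $-\infty$ if there is none. Let $\mathfrak i_\beta=\beta e-\fs-\min(\beta e-\fs)$.

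A \emph{profile} is a measurable family $\rho(x)$ of densities, $x\in\R$. Its height fields at time $0$ are $N_j(x,0,u)=\int_0^x\rho_j(x',u)dx'$ and $Z_j(x,0)=\delta_{jk}\,xs+(\sS N(x,0))_j$. By \eqref{dens}, $N_j(x,0,u)=G_{j,u}(Z_j(x,0,u))$ for a nondecreasing 1-Lipschitz function $G_{j,u}$, which we extend by constants. The Euler equation of generalized hydrodynamics is the fixed-point problem
\begin{equation}\label{euler}
N_j(x,t,u)=G_{j,u}\big(Z_j(x,t,u)\big),\qquad Z_j(x,t)=\delta_{jk}\big(xs+\tfrac t2s'\big)+(\sS N(x,t))_j .
\end{equation}
It has a unique solution (Lemma \ref{lfix}). The energy that this solution carries through the origin in unit time is
\[
\cE(\rho)=-\pi\int s(u)\,N_k(0,1,u)\,du ,
\]
which depends only on the profile in $[-v,v]$.

\begin{theo}\label{tvar}
For all $\beta_l,\beta_r>0$ and $\lambda\in\R$,
\[
F(\lambda;\beta_l,\beta_r)=\max_{\text{profiles }\rho}\Big\{\lambda\,\cE(\rho)-\int_{-v}^0\mathfrak i_{\beta_l}(\rho(x))\,dx-\int_0^v\mathfrak i_{\beta_r}(\rho(x))\,dx\Big\}.
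\]
\end{theo}

\section{Heuristics: rare transfers in an integrable chain}\label{sheur}

This section is a guide and is not used in the proofs.

At low energy, the excitations have large positive or large negative rapidity and travel at speed $v$ or $-v$. The factor $e^{\lambda\Delta_tE}$ then shifts the inverse temperature of the right-movers in $[-vt,0]$ to $\beta_l-\lambda$, and that of the left-movers in $[0,vt]$ to $\beta_r+\lambda$. Each family of movers contributes $\pi c/(12v\beta)$ per site to the logarithm of the partition function, and \eqref{Fcft} follows.

This reasoning treats $E$ and $\tau_t(E)$ as classical variables. It replaces a trace $\Tr e^{\mathsf A}e^{\mathsf C}$ by $\Tr e^{\mathsf A+\mathsf C}$, with $\mathsf A=\log\varrho-\lambda E$ and $\mathsf C=\lambda\tau_t(E)$. We shall see that $\tau_t(E)-E$ is within $o(t)$, in norm, of a function of the initial profile. That is not enough, because conjugation by $e^{\mathsf A}$ could magnify the error exponentially.

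We get around this with a family of operators $\Psi$ built from monodromy matrices. A monodromy matrix behaves as a topological defect line: time evolution only modifies it near its end points. If these are far from the junction, then $\Psi$ and $\tau_t(\Psi)$ both remain bounded under the imaginary-time evolutions of the two halves. On the other hand, the $\Psi$ encode the whole profile. So we can trade $E$ for a polynomial in the $\Psi$, and for this polynomial the order of the exponentials does not matter.

\section{Monodromy matrices and the algebra of macroscopic observables}\label{salg}

In this section and the next the chain is infinite. The energy current is $\jmath_x=i[h_{x-1},h_x]$, so that $i[H,h_x]=\jmath_x-\jmath_{x+1}$. Intervals $I=[p,q)$ are sets of sites, $II'$ is the union of adjacent intervals with $I$ on the left, and $H_I=\sum_{x\in I}h_x$. Error terms are in operator norm. Constants may depend on $j$ and $k$ but not on the interval.

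We use two standard locality estimates, for an operator $O$ supported in an interval $I$. Both hold uniformly in the volume.
\begin{itemize}
\item[(LR)] For each $a>0$ there is $v_a$ such that dropping the terms of $H$ at distance more than $r$ from $I$ changes $\tau_t(O)$ by at most $C|I|\,\|O\|e^{a(v_a|t|-r)}$ \cite{LR,BR}. We set $v_*=2v_1$.
\item[(Ar)] Let $H_*$ be a nearest-neighbour hamiltonian whose terms obey a fixed norm bound, and let $\zeta\in\C$, $|\zeta|\leq2$. Then $\|e^{i\zeta H_*}Oe^{-i\zeta H_*}\|\leq C^{|I|}\|O\|$. Altering the terms at distance more than $r$ from $I$, within the same bound, changes this operator by at most $C^{|I|}e^{-r}\|O\|$ \cite{Araki,PP}.
\end{itemize}

\subsection{Almost additive charges}

On $V_j\otimes V_{j'}$ let
\[
\sR(z)=\sum_J\Pi_J\prod_{J'=J+1}^{(j+j')/2}\frac{z+iJ'}{z-iJ'} .
\]
We take two facts from \cite{KRS}. These matrices obey the Yang--Baxter equation $\sR_{12}(z-z')\sR_{13}(z)\sR_{23}(z')=\sR_{23}(z')\sR_{13}(z)\sR_{12}(z-z')$. And the matrix on $V_j\otimes V_k$ is obtained by fusion: it is the restriction to symmetric tensors of an ordered product of $k$ matrices on $V_j\otimes V_1$, with arguments $z+\frac i2(k+1-2m)$, $1\leq m\leq k$.

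Note that $\sR^{\pm1}$ is analytic for $|\im z|<1$ and that $\sR(z)^{-1}=\sR(\bar z)^*$. For $j=j'$, $\sR(0)$ is the flip. On $V_k\otimes V_k$, $i\sR'(0)\sR(0)^{-1}=-2h$.

Let $L_x(z)$ be $\sR(z)$ acting on an auxiliary space $V_j$ and on site $x$. For $I=[p,q)$ define
\[
M_{j,I}=L_pL_{p+1}\cdots L_{q-1},\qquad W_{j,I}=iM_{j,I}'M_{j,I}^{-1},\qquad X_{j,I}=\frac1{2\pi}\tr W_{j,I},
\]
where $\tr$ is the normalized trace on $V_j$. We drop subscripts when possible. We have $X(z)^*=X(\bar z)$ and
\begin{equation}\label{cocycle}
W_{II'}=W_I+M_IW_{I'}M_I^{-1}.
\end{equation}
From the one-site case it follows that $X(u)\geq0$ for real $u$, and that $X(z)$ decays like $z^{-2}$. For $j=k$ and $z=0$ each $L_x$ is a flip, and \eqref{cocycle} gives $H_I=-\pi X_{k,I}(0)+O(1)$.

\begin{lemma}\label{ladd}
Uniformly for $|\im z|\leq\theta_0<\frac12$:
\begin{itemize}
\item[(a)] $\|M^{\pm1}OM^{\mp1}\|\leq C\|O\|$ for every $O$ acting trivially on the sites of $I$;
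\item[(b)] $W$ and $M^{-1}WM$ both equal $2\pi X+O(1)$, and $X_{II'}=X_I+X_{I'}+O(1)$.
\end{itemize}
Moreover {\rm(c)} $[M_{j',I}(u),X_{j,I}(u)]=O(1)$ for real $u$.
\end{lemma}

\begin{proof}
Take two copies of $V_j$. The Yang--Baxter equation, multiplied by the flip, gives
\begin{equation}\label{RMM}
\check R(\theta)\,M^{(1)}(z-i\theta)M^{(2)}(z+i\theta)=M^{(1)}(z+i\theta)M^{(2)}(z-i\theta)\,\check R(\theta).
\end{equation}
Here $\check R=\sum_{J=0}^jr_J\Pi_J$ with $r_J/r_{J-1}=(J+2\theta)/(J-2\theta)$, and we normalize $r_1=2$. For real $u$ and $|\theta|\leq\theta_0$, put $\Gamma=M(u-i\theta)$. Then \eqref{RMM} reads $\Gamma_1^*\check R\Gamma_1=\Gamma_2\check R\Gamma_2^*$, and $\check R$ is positive definite. So $\Gamma_1^*\Gamma_1$ and $\Gamma_2\Gamma_2^*$ bound each other up to a constant $C$. An operator $O$ acting on the first copy commutes with $\Gamma_2\Gamma_2^*$, whence
\[
O^*\Gamma_1^*\Gamma_1O\leq C\|O\|^2\,\Gamma_2\Gamma_2^*\leq C^2\|O\|^2\,\Gamma_1^*\Gamma_1 .
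\]
This bounds $\Gamma O\Gamma^{-1}$. Exchanging the roles of the copies bounds $\Gamma^{-1}O\Gamma$.

Differentiate \eqref{RMM} at $\theta=0$, and multiply by $(M^{(1)})^{-1}$ on the left and $(M^{(2)})^{-1}$ on the right. This expresses $W^{(2)}-(M^{-1}WM)^{(1)}$ through two conjugates of $\check R'(0)$, so it is $O(1)$ by (a). The trace over the second copy gives the first statement of (b). Additivity follows from \eqref{cocycle} and (a).

For (c), let the two auxiliary spaces be $V_j$ and $V_{j'}$, and take the logarithmic derivative at $z=u$ of $\sR(z-u)M_j(z)M_{j'}(u)=M_{j'}(u)M_j(z)\sR(z-u)$. All factors are unitary, so (b) gives $M_{j'}^{-1}X_jM_{j'}=X_j+O(1)$.
\end{proof}

By additivity and Cauchy's estimate, $X_I(u)$ and $X_I'(u)$ are $O(|I|)$ on the real line.

\subsection{Hole operators}

Let $\varphi_j(u)=\prod_l\frac{u-il/2}{u+il/2}$, where $l=|j-k|+1,|j-k|+3,\dots,j+k-1$, and let $a_j=\varphi_j'/(2\pi i\varphi_j)$. Then $a_j$ is even and positive, $\int a_j=\min(j,k)$, and a Fourier transform shows that $a_j=\delta_{jk}s+(\sS a)_j$. Define
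\[
N_{j,I}(u)=|I|a_j(u)-X_{j,I}(u+\tfrac i2)-X_{j,I}(u-\tfrac i2),\qquad Z_{j,I}=|I|a_j-X_{j+1,I}-X_{j-1,I},
\]
and write $N_{j,I}(f)=\int fN_{j,I}$. Any bounded analytic function $f$ on the strip $|\im u|\leq\frac12$ satisfies $f=s*\big(f(\cdot+\frac i2)+f(\cdot-\frac i2)\big)$. Hence
\begin{equation}\label{XN}
X_j=s*(|I|a_j-N_j),\qquad Z_j=\delta_{jk}|I|s+(\sS N)_j,\qquad H_I=e_0|I|+\pi N_{k,I}(s)+O(1),
\end{equation}
with $e_0=-\pi\int sa_k$.

Write $V_j\otimes V_j=\C\Omega\oplus\cV$, where $\Omega$ is the normalized singlet. Let $\Lambda=\sum_JJ(J+1)\Pi_J$ and $D=\Pi_0+\Lambda^{1/2}$. The next lemma is the usual fusion relation, with the inner product kept track of.

\begin{lemma}\label{lfus}
Under a fixed unitary identification of $\cV$ with $V_{j+1}\otimes V_{j-1}$,
\[
\mathbb M:=\varphi_j^{|I|}\,D\,M^{(1)}(u-\tfrac i2)M^{(2)}(u+\tfrac i2)\,D^{-1}=\begin{pmatrix}1&B_I\\0&A_I\end{pmatrix},\qquad A_I=\varphi_j^{|I|}M_{j+1,I}(u)M_{j-1,I}(u).
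\]
\end{lemma}

\begin{proof}
By multiplicativity and fusion it suffices to treat one site of spin $\frac12$. Then $L(z)=(z-\frac i2-i\mathbf S\cdot\boldsymbol\sigma)/(z-\frac i2(j+1))$. For two auxiliary spins of any sizes, with $\mathbf m=\mathbf S_1-\mathbf S_2$, the numerator of $L^{(1)}(u-i\theta)L^{(2)}(u+i\theta)$ is
\[
u^2-iu-\tfrac14+\theta^2-\mathbf S_1\cdot\mathbf S_2-(iu+\tfrac12)\,\boldsymbol\sigma\cdot(\mathbf S_1+\mathbf S_2)+\boldsymbol\sigma\cdot\big(\theta\mathbf m-\tfrac14[\Lambda,\mathbf m]\big).
\]
Compare $V_j\otimes V_j$ at $\theta=\frac12$ with $V_{j+1}\otimes V_{j-1}$ at $\theta=0$. The denominators agree. So do all terms but the last, on each total spin $J\geq1$. In both cases the last term changes $J$ by one. It equals $(\theta-\frac J2)\boldsymbol\sigma\cdot\mathbf m$ from $J-1$ to $J$, and $(\theta+\frac J2)\boldsymbol\sigma\cdot\mathbf m$ from $J$ to $J-1$. In the first case the singlet is therefore invariant, and its eigenvalue is $\varphi_j^{-1}$.

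For spins $s_1,s_2$, the matrix elements of $\mathbf m$ between $J$ and $J-1$ in the standard basis are $[(J^2-(s_1-s_2)^2)((s_1+s_2+1)^2-J^2)]^{1/2}$ times factors independent of $s_1,s_2$ \cite{CSh}. After conjugation by $D$ in the first case, both cases give $\mp\frac J2[(J^2-1)((j+1)^2-J^2)]^{1/2}$ times these factors, for $J\geq2$.
\end{proof}

For real $u$ the matrix $A$ is unitary. By Lemma \ref{ladd},
\begin{equation}\label{AZ}
-iA^{-1}A'=2\pi Z+O(1),\qquad -iA'A^{-1}=2\pi Z+O(1).
\end{equation}
Define a column $w_I(u)$ of operators, indexed by a basis of $\cV$, through
\[
\mathbb W:=D\,W^{(1)}(u-\tfrac i2)\,D^{-1}=\begin{pmatrix}2\pi X(u-\frac i2)&*\\w&Q\end{pmatrix}.
\]
The column $w$ is the image of the traceless part of $W(u-\frac i2)$ under a fixed linear bijection. So $Q=2\pi X(u-\frac i2)+O(\|w\|)$. By \eqref{cocycle}, $w_{II'}=w_I+A_Iw_{I'}$. Equivalently,
\[
\cM_I=\begin{pmatrix}A_I&w_I\\0&1\end{pmatrix}\quad\text{satisfies}\quad\cM_{II'}=\cM_I\cM_{I'} .
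\]

\begin{propo}\label{pcar}
Uniformly for real $u$,
\[
w^*w=2\pi N,\qquad B=-w^*A,\qquad ww^*=2\pi(Z-N)+O(|I|^{1/2}),
\]
and $w=O(|I|^{1/2})$, $w'=O(|I|^{3/2})$. Both $w$ and $B$ are analytic for $0\leq\im u\leq\frac12$, and they are $O(1)$ on the line $\im u=\frac12$.
\end{propo}

\begin{proof}
Let $\cN=\varphi_j^{|I|}DM^{(1)}(u-i\theta)M^{(2)}(u+i\theta)D^{-1}$ and $\hat R=D^{-1}\check R(\theta)D^{-1}$. For real $u$ and $\theta$, \eqref{RMM} says that $\cN^*\hat R\,\cN=\hat R$. Put $\theta=\frac12-\epsilon$ and expand in $\epsilon$ at fixed $I$. Since $\check R(\frac12)=\Lambda$, we have $\hat R={\rm diag}(2\epsilon,1+\epsilon r)+O(\epsilon^2)$ with a fixed matrix $r$. Also
\[
\cN=(1+\epsilon\,\Xi)\,\mathbb M+O(\epsilon^2),\qquad\Xi=2\mathbb W-i\mathbb M'\mathbb M^{-1}-2\pi|I|a_j ,
\]
and the first column of $\mathbb M'\mathbb M^{-1}$ vanishes. The $(1,1)$ entry of the identity, at order $\epsilon^2$, is $w^*w=2\pi N$. The $(1,2)$ entry at order $\epsilon$ is $B=-w^*A$. The $(2,2)$ entry at order $\epsilon$, conjugated by $A$, is $2ww^*=\Xi_{22}+\Xi_{22}^*+r-ArA^*$. With \eqref{AZ} this gives $ww^*+w^*w=2\pi Z+O(1+\|w\|)$, and hence $w=O(|I|^{1/2})$.

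The function $w$ is rational, with $O(|I|)$ poles, all in a fixed finite set off the real line. Multiply by Blaschke products and apply the maximum principle in each half plane. This extends the bound $O(|I|^{1/2})$ to a strip of width of order $1/|I|$, and Cauchy's estimate then bounds $w'$.

Finally, $\mathbb M\Omega=\Omega$ implies $\mathbb MD\,O^{(1)}\Omega=D\,(MOM^{-1})^{(1)}\Omega$, where $M=M(u-\frac i2)$ and $O$ is any matrix on $V_j$. The last assertion thus follows from Lemma \ref{ladd}.
\end{proof}

In particular $0\leq N_j\leq Z_j+O(|I|^{1/2})$. From \eqref{XN} we also get $Z_j\geq0$ and $\int N_j\leq k|I|$.

\subsection{Macroscopic observables}\label{smacro}

Let $n\to\infty$ be a scale parameter. Bounded families $(O_n)$ of operators, modulo those that tend to zero in norm, form a $C^*$-algebra. Let $\fM$ be its unital $C^*$-subalgebra generated by
\[
n^{-1}N_{j,[nx,ny)}(f),\qquad j\geq1,\quad x<y,\quad f\in C_0(\R).
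\]
Let $\fM_K$ be generated by those with $-K\leq x<y\leq K$. The translates of $s$ span a dense subspace of $C_0(\R)$, since $\hat s$ has no zero. So by \eqref{XN}, the families $n^{-1}X_{j,[nx,ny)}(u)$ with real $u$ also generate $\fM$. Up to $o(1)$, each of them is a sum of terms on blocks of length $\sqrt n$, and therefore $\fM$ is commutative.

By additivity and Proposition \ref{pcar}, every character of $\fM$ maps the generators to $\int_x^y\!\int f\rho_j$ for some profile $\rho$. We identify an element $Y$ of $\fM$ with the corresponding continuous function $Y(\rho)$ on this compact set of profiles. Similarly, a translation-invariant state $\nu$ defines a density by $\int f\rho^\nu_j=\lim_{|I|\to\infty}\nu(N_{j,I}(f))/|I|$. The convergence is uniform in $\nu$, so $\nu\mapsto\rho^\nu$ is affine and weakly continuous.

Let $\phi(y,u)=\int\hat\phi(\kappa,u)e^{2\pi i\kappa y}d\kappa$ be a Schwartz function with compact support in $u$. For $I=[nx_-,nx_+)$ and a given $j$, put
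\[
\Psi_I[\phi]=\frac1{2\pi n}\iint\hat\phi(\kappa,u)\;w_I(u)^*\,w_I(u+\kappa/n)\,du\,d\kappa .
\]
A tilde will indicate evaluation at $u+\kappa/n$. Integrating \eqref{AZ} gives, for intervals of length $O(n)$,
\begin{equation}\label{Ashift}
A^{-1}\tilde A=e^{2\pi i\kappa Z(u)/n}+O\big((1+\kappa^2)/n\big).
\end{equation}

\begin{propo}\label{pstatic}
$\Psi_I[\phi]$ belongs to $\fM$, and its value at $\rho$ is
\[
\int du\int_{x_-}^{x_+}dx\;\phi\big(Z_j(x,0,u)-Z_j(x_-,0,u),\,u\big)\,\rho_j(x,u).
\]
\end{propo}

\begin{proof}
Cut $I$ into $m$ equal blocks. Use subscripts $l$, $<l$, $\leq l$, $>l$ for blocks and their unions, so that $w=\sum_lA_{<l}w_l$. In $w^*\tilde w$, the terms that pair block $l$ with later blocks add up to $-B_l\,A_{\leq l}^{-1}\tilde A_{\leq l}\,\tilde w_{>l}$. For fixed $\kappa$, \eqref{Ashift} shows that they contribute $n^{-1}\int B_l\,G_n\,\tilde w_{>l}\,du+o(1)$, where the operator-valued functions $G_n(u)$ are uniformly Lipschitz and have a common compact support. Convolve $G_n$ with a Gaussian of width $\delta$. As $B_l$ and $\tilde w_{>l}$ are $O(\sqrt n)$, this costs $O(\delta)$. The contour can now be moved to $\im u=\frac12$, where $B_l$ and $\tilde w_{>l}$ are $O(1)$. So these terms tend to zero, also after the integral over $\kappa$, by dominated convergence. The remaining off-diagonal terms are adjoints of terms of the same kind.

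In the diagonal terms, $A_{<l}^{-1}\tilde A_{<l}$ is given by \eqref{Ashift}, and $Z_{<l}$ commutes with $w_l$. Replacing $\tilde w_l$ by $w_l$ costs $O(1/m)$ in total, by the bound on $w'$. What is left is $n^{-1}\sum_l\int\phi(Z_{<l}(u)/n,u)N_l(u)\,du$. The first factor is equicontinuous in $u$, so a partition of unity in $u$ shows that this family lies in $\fM$. Its value is a Riemann sum for the stated integral. Let $m\to\infty$.
\end{proof}

\section{Scattering data and the Euler evolution}\label{seuler}

\subsection{The Euler equation}

We shall use the following observation repeatedly.

\begin{lemma}\label{lseq}
Let $(\alpha_j)_{j\geq0}$ be bounded, with $\alpha_0=0$ and $\alpha_j\leq r\delta_{jk}+\frac12(\alpha_{j-1}+\alpha_{j+1})$ for $j\geq1$, where $r\geq0$. Then $\alpha_j\leq2rk$ for all $j$.
\end{lemma}

\begin{proof}
The sequence $\alpha_j-2r\min(j,k)$ is convex and bounded, hence nonincreasing.
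\end{proof}

\begin{lemma}\label{lfix}
For each profile, $x\in\R$ and $t\geq0$, equation \eqref{euler} has a unique solution with $\sup_j\|N_j\|_1<\infty$. It depends only on the profile through the functions $G_{j,u}$ between $Z_j(x-vt,0,u)$ and $Z_j(x+vt,0,u)$. It satisfies $N(x-vt,0)\leq N(x,t)\leq N(x+vt,0)$, and the same inequalities hold for $Z$.
\end{lemma}

\begin{proof}
Since $\int s=\frac12$, the $L^1$ distances between the components of two solutions satisfy Lemma \ref{lseq} with $r=0$. For existence, note that $xs+\frac t2s'=(x-vt\tanh\pi u)s$. So $N(x-vt,0)$ is a subsolution and $N(x+vt,0)$ a supersolution of a monotone fixed-point problem. Iteration from the first converges monotonically to a solution between them.
\end{proof}

Uniqueness at $t=0$, with the origin moved to $x_-$, shows that the functions in Proposition \ref{pstatic} determine the profile on $[x_-,x_+]$. Indeed they determine the derivatives of the corresponding functions $G_{j,u}$. By the Stone--Weierstrass theorem:
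\begin{equation}\label{generate}
\text{the }\Psi_{[-Kn,Kn)}[\phi]\text{ with }j\geq1\text{ and }\hat\phi\in C_c^\infty(\R^2)\text{ generate }\fM_K .
\end{equation}

\subsection{Motion of the monodromy matrices}

Differentiating the Yang--Baxter equation gives Sutherland's relation \cite{Suth},
$[h_x,L_xL_{x+1}]=\frac i2(L_x'L_{x+1}-L_xL_{x+1}')$. It is equivalent to $(H+g_x)L_x=L_x(H+g_{x+1})$, where
\begin{equation}\label{gdef}
g_x=L_xh_{x-1}L_x^{-1}-h_{x-1}-\tfrac i2L_x'L_x^{-1}.
\end{equation}
Hence, for $I=[p,q)$,
\begin{equation}\label{HW}
[H,M]=Mg_q-g_pM,\qquad [H,W]=[W,g_p]-i\partial_zg_p+iM(\partial_zg_q)M^{-1}.
\end{equation}
With Lemma \ref{ladd}(b), this shows that $[H,X_I(u)]=O(1)$ for real $u$.

Sutherland's relation is inherited by scalar multiples and by the products $L^{(1)}_x(z)L^{(2)}_x(z')$, the prime denoting a simultaneous shift of both arguments. So \eqref{HW} holds for $M^{(1)}(z)M^{(2)}(z')$ and $W^{(1)}(z)$. Setting $z,z'=u\mp\frac i2$ and reading off the lower blocks, we obtain
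\begin{equation}\label{lax}
[H,\cM_I]=\cM_I\,\fg_q-\fg_p\,\cM_I,\qquad \fg_x=\begin{pmatrix}g_x&d_x\\0&0\end{pmatrix}.
\end{equation}
From now on $g_x$ is \eqref{gdef} with $A_x$ in place of $L_x$. It is self-adjoint for real $u$. Both $g_x$ and $d_x$ act on sites $x-1,x$ only, and they are bounded on the real line together with their derivatives.

We call a site or an auxiliary space \emph{polarized} if it is in its highest weight state, and write $\Uparrow$ for the state of an interval in which every site is polarized. If the auxiliary space is polarized too, $M(z)$ acts as the identity. Since $X_I$ conserves $S^z$, Lemma \ref{ladd}(b) shows that $\Uparrow$ is an eigenvector of $X_I(u)$ with eigenvalue $O(1)$. The polarized state therefore has density $\rho_j=a_j$.

\begin{lemma}\label{lrelax}
Let $u$ lie in a compact subset of $\R$, and let $\xi\in\cV$ be a unit vector. Up to an error exponentially small in $|I|$, the space $\cV$ and the leftmost site are polarized in $A_I(u)(\xi\otimes\!\Uparrow)$.
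\end{lemma}

\begin{proof}
Consider first a single $M_{j',I}$ and a weight vector of $V_{j'}$. The factors act from right to left, and each meets a fresh polarized site. It either leaves both spaces unchanged or raises the auxiliary weight. If the auxiliary space is not polarized, the incoming vector has nonzero components on the two largest total spins, where $\sR(u)$ has different eigenvalues. The first outcome then has an amplitude of modulus less than one. Different histories end in orthogonal states. So the auxiliary space becomes polarized exponentially fast, and after that nothing changes.

Now cut $I$ into three equal parts and use Lemma \ref{lfus}. The right part polarizes $V_{j-1}$, the middle part then polarizes $V_{j+1}$, and the left part contributes a phase.
\end{proof}

\subsection{The Euler limit in operator norm}

To identify the dynamics on $\fM$, we surround a large interval by polarized sites. Represent the observables on the Hilbert space of local excitations of the polarized state. Let $P_K$ project on the vectors that are polarized outside $[-Kn,Kn)$. By additivity, the family $P_K$ commutes with $\fM$. The map $Y\mapsto YP_K$ is an isometry of $\fM_K$ onto $\fM P_K$, and the characters of $\fM P_K$ are profiles equal to $a$ outside $[-K,K]$.

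The polarized state is stationary. Applying (LR) to the projector on the unpolarized states of each distant site, and summing over sites, we get
\begin{equation}\label{pad}
\|(1-P_{K+v_*})\,e^{itH}P_K\|\leq Ce^{-n/C},\qquad |t|\leq n .
\end{equation}

Fix $K$, $j$ and a real $\phi\in C_c^\infty(\R^2)$. For $0\leq t\leq1$ put $\phi_t(y,u)=\phi(y+x_-a_j(u)+\frac t2a_j'(u),u)$. Choose $x_-<-K$ so that every $\phi_t$ vanishes for $y\leq0$. Then choose $x_+>K$ so that every $\phi_t$ vanishes for $y\geq(x_+-K)a_j(u)$. Let $I=[p,q)=[nx_-,nx_+)$.

\begin{lemma}\label{lcons}
$P_K\big(\partial_t\Psi_I[\phi_t]+in[H,\Psi_I[\phi_t]]\big)P_K\to0$, uniformly in $t\in[0,1]$.
\end{lemma}

\begin{proof}
The operator $in[H,\Psi_I[\phi_t]]$ is the integral of $\hat\phi_t/2\pi$ against $i[H,w^*\tilde w]$. By \eqref{lax},
\[
i[H,w^*\tilde w]=iw^*(g_p-\tilde g_p)\tilde w+i\big(d_p^*\tilde w-w^*\tilde d_p\big)+i\big(w^*\tilde A\tilde d_q-d_q^*A^*\tilde w\big).
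\]

The first term is $-i\frac\kappa nw^*g_p'\tilde w+O(\kappa^2/n)$. When $\cV$ and the sites $p-1,p$ are polarized, $g_p$ acts as $\pi a_j(u)$, so $g_p'$ acts as $\pi a_j'(u)$. Write $\tilde w_I=\tilde w_{I'}+\tilde A_{I'}\tilde w_{I\setminus I'}$, where $I'$ consists of the first $\sqrt n$ sites. Lemma \ref{lrelax} gives $(g_p'-\pi a_j')\tilde wP_K=o(\sqrt n)$ for each $\kappa$. The first term therefore contributes $-\Psi_I[\frac12a_j'\partial_y\phi_t]+o(1)$, which cancels $\partial_t\Psi_I[\phi_t]$.

In the other terms, shift $u$ by $-\kappa/n$ wherever $\tilde w$ occurs. Up to $O(n^{-1/2})$ we may then ignore the shifts in $\hat\phi_t$ and $d$, use \eqref{Ashift}, and integrate over $\kappa$. The second term becomes a multiple of $\phi_t(0,u)=0$. The third becomes a multiple of $w^*A\,\phi_t(Z_I/n,u)\,d_q$ minus its adjoint. Let $I''=[Kn,q-1)$. By additivity, $Z_I=Z_{[p,Kn)}+Z_{I''}+O(1)$. Here $Z_{[p,Kn)}\geq0$, and $Z_{I''}$ acts on the range of $d_qP_K$ as the number $n(x_+-K)a_j+O(1)$. The function $\phi_t$ is operator Lipschitz in $y$, because $\kappa\hat\phi_t$ is integrable. Hence $\phi_t(Z_I/n,u)\,d_qP_K=O(1/n)$, and the third term contributes $O(n^{-1/2})$.
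\end{proof}

\begin{propo}\label{peuler}
The map $(O_n)\mapsto(\tau_n(O_n))$ sends $\fM$ into itself. The family $n^{-1}\int_0^n\tau_t(\jmath_0)\,dt$ belongs to $\fM_v$, and its value at $\rho$ is $\cE(\rho)$.
\end{propo}

\begin{proof}
Fix $K_0$, write $P^m=P_{K_0+mv_*}$, and apply Lemma \ref{lcons} with $K=K_0+3v_*$. Integrating in time and using \eqref{pad}, we find that $P^2\big(\tau_n(\Psi_I[\phi_1])-\Psi_I[\phi_0]\big)P^0=0$ in the quotient algebra. There we also have $P^0\leq\tau_n(P^1)\leq P^2$, and $P^1$ commutes with $\fM$. So the factor $P^2$ can be dropped:
\begin{equation}\label{conserved}
\tau_n(\Psi_I[\phi_1])\,P^0=\Psi_I[\phi_0]\,P^0 .
\end{equation}

For a profile $\rho'$ equal to $a$ outside $[-K,K]$, and $t\in\{0,1\}$, define
\[
N^t(x)=xa+\tfrac t2a'+\int_{-\infty}^x(\rho'-a),\qquad Z^t_j(x)=\delta_{jk}\big(xs+\tfrac t2s'\big)+(\sS N^t(x))_j .
\]
Then $N_j^t=G^t_{j,u}(Z_j^t)$, with $G^t_{j,u}(y)=y$ for very negative $y$. By Proposition \ref{pstatic}, the value of $\Psi_I[\phi_t]$ at $\rho'$ is $\iint\phi(y,u)\,\partial_yG^t_{j,u}(y)\,dy\,du$. As $j$ and $\phi$ vary these values determine $G^t$, and hence $\rho'$ by the uniqueness argument of Lemma \ref{lfix}.

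The elements $Y\in\fM$ with $\tau_n(Y)P^0\in\fM P^0$ form a closed subalgebra. It contains every $Y$ with $YP^1=0$. By \eqref{conserved} it also contains real functions that separate the characters of $\fM P^1$. So it is all of $\fM$, and $Y\mapsto\tau_n(Y)P^0$ is a homomorphism, dual to a continuous map $\rho\mapsto\rho'$ of profiles. By \eqref{conserved}, the functions $G^1$ of $\rho'$ are the functions $G^0$ of $\rho$. After subtracting the height of $\rho$ at the origin, this says that the height fields of $\rho'$ solve \eqref{euler} at $t=1$.

Let $Y$ be a generator of $\fM$, and choose $Y'\in\fM_{K_0}$ with $(\tau_n(Y)-Y')P^0=0$. For large $K_0$, (LR) lets us represent $\tau_n(Y)$ by operators supported in $[-K_0n,K_0n)$. Multiplication by $P^0$ is isometric on such operators, so $\tau_n(Y)=Y'$.

Finally, $\int_0^n\tau_t(\jmath_0-\jmath_p)\,dt=H_{[p,0)}-\tau_n(H_{[p,0)})$. Take $p$ far out in the polarized region. Then $\tau_t(\jmath_p)P^0$ is exponentially small, and the height there changes by $\frac12a'$, with $\int sa_k'=0$. By \eqref{XN}, the family $n^{-1}\int_0^n\tau_t(\jmath_0)\,dt\;P^0$ has the value $\cE(\rho)$. We remove $P^0$ as before. By Lemma \ref{lfix}, $\cE$ depends only on the profile in $[-v,v]$.
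\end{proof}

\section{Energy flow and its large deviation function}\label{sld}

We return to the finite chain and take $n$ to be the time of the second measurement. Since $R/n\to\infty$, (LR) shows that Proposition \ref{peuler} still applies.

\subsection{Stability under imaginary-time evolution}

Fix real $\xi_l,\xi_r$. Let $H_*=\xi_lH_l+\xi_rH_r$ and $\gamma_\zeta=e^{i\zeta H_*}(\cdot)e^{-i\zeta H_*}$. We call a bounded family $(O_n)$ \emph{stable} if
\[
\sup_{\zeta\in\C,\ |\zeta|\leq1}\|\gamma_\zeta(O_n)-O_n\|\to0 .
\]
Stable families form a $*$-algebra. Stability is a property of the family itself and not of its class in $\fM$. Write $E_I$ for the part of $E$ made of the terms $h_x$ with $x\in I$.

\begin{propo}\label{pstable}
Let $I=[p,q)=[-Kn,Kn)$, where $K$ exceeds a constant that depends only on $k,\xi_l,\xi_r$. For all $j$ and all $\hat\phi\in C_c^\infty(\R^2)$, the families
\[
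\frac{E_I}n,\qquad\frac1n\int_0^n\tau_t(\jmath_p+\jmath_q)\,dt,\qquad\Psi_I[\phi],\qquad\tau_n(\Psi_I[\phi])
\]
are stable.
\end{propo}

\begin{proof}
\emph{Step 1: far from the junction, $\gamma_\zeta$ is a time translation.} Let $O$ act on sites $p-1,p$. By (LR), $\tau_t(O)=\sum_rO_r$, where $O_r$ is supported within distance $r$ of $p$ and $\|O_r\|\leq C\|O\|e^{a(v_at-r)}$. The hamiltonians $H_*$ and $\xi_lH$ agree to the left of the junction. So (Ar) bounds $(\gamma_\zeta-\tau_{\xi_l\zeta})(O_r)$ by $C_1^{r+1}e^{-|p|}\|O_r\|$. Choose $e^a>C_1$, sum over $r$, and take $K\geq av_a+1$. This gives
\begin{equation}\label{far}
\|\gamma_\zeta\tau_t(O)-\tau_{t+\xi_l\zeta}(O)\|\leq C\|O\|e^{-n},\qquad0\leq t\leq n,\quad|\zeta|\leq2 .
\end{equation}
The same holds at $q$, with $\xi_r$. By (Ar), $\tau_{t+\xi_l\zeta}(O)$ is bounded. Shifting the contour in $t$ then shows that the second family is stable.

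\emph{Step 2: reduction to a bound.} For real $\zeta$, $\gamma_\zeta$ is an isometry. If an interval $I'$ stays away from the junction, then $[H_*,X_{I'}(u)]$ is a multiple of $[H,X_{I'}(u)]=O(1)$. By additivity, $\gamma_\zeta$ therefore fixes every element of $\fM$. The three remaining families lie in $\fM$, by \eqref{XN} and Propositions \ref{pstatic} and \ref{peuler}. By Vitali's theorem it is enough to prove that $\gamma_\zeta$ keeps them bounded for $|\zeta|\leq2$. For $E_I/n$ this follows from (Ar).

Call a family of block matrices \emph{tame} if it has the form
\[
\begin{pmatrix}O(1)&O(\sqrt n)\\0&1\end{pmatrix},
\]
uniformly for $|\zeta|\leq2$ and for $u$ in compact subsets of $\R$. Products of tame families are tame, and $\cM_{I'}$ is tame if $|I'|=O(n)$. Since $\gamma_\zeta(O^*)=\gamma_{\bar\zeta}(O)^*$, it suffices to show that $\gamma_\zeta(\cM_I)$ and $\gamma_\zeta\tau_n(\cM_I)$ are tame.

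\emph{Step 3: the space-like line.} Split $I$ into the two sites next to the junction and the two intervals $I'$ that remain. The factor of $\gamma_\zeta(\cM_I)$ coming from the two sites is bounded, by (Ar). For each $I'$, \eqref{lax} is a linear differential equation in $\zeta$ for $\gamma_\zeta(\cM_{I'})$. Its coefficients $\gamma_\zeta(\fg_x)$ multiply on the left and on the right, and they are bounded by (Ar). So $\gamma_\zeta(\cM_{I'})$ is $\cM_{I'}$ multiplied on both sides by bounded matrices with last row $(0,1)$. Hence $\gamma_\zeta(\cM_I)$ is tame.

\emph{Step 4: the time-like lines.} Define $\cU_x(t)$ by $\partial_t\,\cU_x=-i\tau_t(\fg_x)\,\cU_x$ and $\cU_x(0)=1$. By \eqref{lax},
\begin{equation}\label{wilson}
\tau_t(\cM_{[x,x')})=\cU_x(t)\,\cM_{[x,x')}\,\cU_{x'}(t)^{-1},\qquad\cU_x=\begin{pmatrix}U_x&\omega_x\\0&1\end{pmatrix}.
\end{equation}
For real $t$, $U_x$ is unitary and $\omega_x=O(t)$. We claim that $\omega_x(n)=O(\sqrt n)$ for $x=p,q$.

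Take $I'=[x,x')$ of length $(2v_*+2)n$. At $t=n$, the upper right entry of \eqref{wilson} gives
\[
\omega_x=U_x\,A_{I'}\,U_{x'}^{-1}\,\omega_{x'}+O(\sqrt n).
\]
By (LR), $\cU_x(n)$ and $\cU_{x'}(n)$ act trivially on the middle $2n$ sites of $I'$, up to exponentially small errors. Take the partial expectation over these sites in the product state with highest weight on the first $n$ and lowest weight on the last $n$. For $n$ sites, the matrix $\langle\Uparrow|A|\Uparrow\rangle$ on $\cV$ preserves weights. By Lemma \ref{lrelax} it is exponentially close to a multiple of the projector on the highest weight. By rotation invariance, the other half gives a multiple of the projector on the lowest weight. The product is exponentially small, and the claim follows.

So $\cU_p(n)$ is tame. For bounded complex $z$, the cocycle property $\cU_p(t+z)=\tau_t(\cU_p(z))\,\cU_p(t)$ gives
\[
\tau_z(\cU_p(t))=\tau_t(\cU_p(z))\;\cU_p(t)\;\cU_p(z)^{-1},
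\]
and $\cU_p(z)^{\pm1}$ is bounded by (Ar). This matrix is therefore tame at $t=n$, and it and its inverse are $O(n)$ for $0\leq t\leq n$. Take $z=\xi_l\zeta$. By \eqref{far}, $\gamma_\zeta(\cU_p(t))$ solves the same linear equation in $t$, up to $O(e^{-n})$ in the coefficient. Hence $\gamma_\zeta(\cU_p(n))$ is tame. In the same way $\gamma_\zeta(\cU_q(n)^{-1})$ is tame. With Step 3 and \eqref{wilson}, $\gamma_\zeta\tau_n(\cM_I)$ is tame.
\end{proof}

\subsection{Removing the order of the measurements}

\begin{propo}\label{porder}
For every real $\lambda$,
\[
\log\cZ_n(\lambda)=\log\Tr\exp\big(\log\varrho+\lambda(\tau_n(E)-E)\big)+o(n).
\]
\end{propo}

\begin{proof}
For self-adjoint matrices $\mathsf A$ and $\mathsf C$, put $\varepsilon_r=e^{r\mathsf A}\mathsf Ce^{-r\mathsf A}-\mathsf C$. Then
\begin{equation}\label{GT}
\Tr e^{\mathsf A+\mathsf C}\leq\Tr e^{\mathsf A}e^{\mathsf C}\leq\exp\Big(\sup_{0\leq r\leq1/2}\|\varepsilon_r\|\Big)\Tr e^{\mathsf A+\mathsf C}.
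\end{equation}
The first inequality is Golden--Thompson. For the second, $e^{r\mathsf A}e^{r\mathsf C}$ solves a linear equation with generator $\mathsf A+\mathsf C+\varepsilon_r$. So $e^{\mathsf A/2}e^{\mathsf C/2}$ is the limit of products of $m$ factors $e^{\varepsilon_r/2m}e^{(\mathsf A+\mathsf C)/2m}$. Now use $\Tr e^{\mathsf A}e^{\mathsf C}=\|e^{\mathsf A/2}e^{\mathsf C/2}\|_2^2$ and H\"older's inequality, with the Schatten $2m$-norm on each factor.

Take $\mathsf A=\log\varrho-\lambda E$ and $\mathsf C=\lambda\tau_n(E)$, so that $\cZ_n(\lambda)=\Tr e^{\mathsf A}e^{\mathsf C}$. Only the upper bound remains to be proved. Up to constants, $\mathsf A$ and $\lambda E$ are both of the form $H_*$. Choose $K$ so that Proposition \ref{pstable} applies to both. Given $\delta>0$, \eqref{generate} provides a self-adjoint polynomial $Y_n$ in finitely many $\Psi_I[\phi]$ and their adjoints such that $\|Y_n-E_I/n\|\leq\delta$ for large $n$. Put
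\[
E'=E-E_I+nY_n,\qquad\mathsf C'=\lambda\tau_n(E').
\]

First, $(E'-E)/n$ is stable for $\lambda E$. The function $e^{-r\lambda E'}e^{r\lambda E}$ solves a linear equation with generator $\lambda e^{-r\lambda E}(E-E')e^{r\lambda E}$. Hence
\[
\|e^{-\mathsf C'/2}e^{\mathsf C/2}\|\leq e^{|\lambda|\delta n/2+o(n)},\qquad\text{so}\qquad\Tr e^{\mathsf A}e^{\mathsf C}\leq e^{|\lambda|\delta n+o(n)}\Tr e^{\mathsf A}e^{\mathsf C'} .
\]
Second, $i[H,E-E_I]=\frac12(\jmath_p+\jmath_q)$, and therefore
\[
\tau_n(E')=E-E_I+n\,\tau_n(Y_n)+\frac12\int_0^n\tau_t(\jmath_p+\jmath_q)\,dt .
\]
Here $E$ commutes with $\mathsf A$, and the other terms, divided by $n$, are stable for $\mathsf A$. So \eqref{GT} gives $\Tr e^{\mathsf A}e^{\mathsf C'}\leq e^{o(n)}\Tr e^{\mathsf A+\mathsf C'}$. Finally $\Tr e^{\mathsf A+\mathsf C'}\leq e^{|\lambda|\delta n}\Tr e^{\mathsf A+\mathsf C}$, and $\delta$ is arbitrary.
\end{proof}

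\subsection{The variational formula}

What remains is a mean-field problem of the type studied in \cite{PRV}. Densities form a compact convex set in the weak topology. On it, $\fs$ is concave, upper semicontinuous and bounded above, because the entropy per site is affine and upper semicontinuous \cite{BR}.

Let $f=(f_j)$ be a finite family of real functions in $C_0(\R)$, and write $\langle f,\rho\rangle=\sum_j\int f_j\rho_j$. By additivity, $N_I(f)=\sum_jN_{j,I}(f_j)$ is approximated, with an arbitrarily small error per site, by the finite-range hamiltonians $m^{-1}\sum_xN_{[x,x+m)}(f)$. The Gibbs variational principle \cite{BR} and convex duality then give
\begin{equation}\label{dual}
\pp(f):=\lim_{|I|\to\infty}\frac{\log\Tr e^{-N_I(f)}}{|I|}=\max_\rho\big(\fs(\rho)-\langle f,\rho\rangle\big),\qquad\fs(\rho)=\inf_f\big(\pp(f)+\langle f,\rho\rangle\big).
\end{equation}

\begin{propo}\label{pmf}
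Let $Y\in\fM_v$ be represented by self-adjoint operators $Y_n$ on the sites of $[-vn,vn)$. With the trace taken over these sites,
\[
\lim_{n\to\infty}\frac1n\log\Tr e^{nY_n}=\max_\rho\Big(Y(\rho)+\int_{-v}^v\fs(\rho(x))\,dx\Big).
\]
Every profile on $[-v,v]$ for which the integral is finite is a character of $\fM_v$.
\end{propo}

\begin{proof}
For a dyadic partition of $[-v,v]$ into cells $\Delta$, let $\rho_\Delta$ be the average of $\rho$ over $\Delta$. The sums $\sum|\Delta|\,\fs(\rho_\Delta)$ decrease to $\int\fs(\rho(x))dx$ under refinement. This follows from Jensen's inequality, almost everywhere convergence of the averages, and Fatou's lemma. In particular the integral is upper semicontinuous in $\rho$.

For the lower bound, choose for each cell a state of density $\rho_\Delta$ and entropy $\fs(\rho_\Delta)$. Take the product of the restrictions of these states to blocks of length $\sqrt n$. Its entropy is at least $n\sum|\Delta|\,\fs(\rho_\Delta)-o(n)$. By independence, the generators of $\fM_v$ converge in mean square to their values at the step profile $(\rho_\Delta)$, which is thus a character. Apply the Gibbs inequality to this state and refine the partition.

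For the upper bound, let $\Theta(Y)$ be the upper limit of $n^{-1}\log\Tr e^{nY_n}$. It is monotone in $Y$. We claim that $\Theta(\max(Y,Y'))\leq\max(\Theta(Y),\Theta(Y'))$. Given $\delta>0$, there are real continuous functions $\chi,\chi'$ of $Y_n-Y_n'$, with $\chi^2+\chi'^2=1$, such that $\max(Y,Y')\leq\chi Y\chi+\chi'Y'\chi'+\delta$. The operator $\chi Y_n\chi+\chi'Y_n'\chi'$ is a compression of $Y_n\oplus Y_n'$, so the claim follows from the min-max principle.

Let $m_0$ be the maximum in the statement, and let $\rho$ be a character. By \eqref{dual} there are a partition and families $f_\Delta$ with
\[
Y(\rho)+\sum|\Delta|\big(\pp(f_\Delta)+\langle f_\Delta,\rho_\Delta\rangle\big)<m_0+\delta .
\]
The affine function $Y_\rho(\rho')=Y(\rho)+\delta-\sum|\Delta|\langle f_\Delta,\rho'_\Delta-\rho_\Delta\rangle$ exceeds $Y$ near $\rho$. Its trace factorizes over the cells, so $\Theta(Y_\rho)<m_0+2\delta$. By compactness, $Y$ lies below the maximum of finitely many $Y_\rho$. Hence $\Theta(Y)\leq m_0+2\delta$.
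\end{proof}

\begin{proof}[Proof of Theorem \ref{tvar} and of the first part of Theorem \ref{tmain}]
We have $\tau_n(E)-E=\int_0^n\tau_t(\jmath_0)dt+O(1)$. By Proposition \ref{peuler}, we may replace this operator in Proposition \ref{porder} by $n$ times a representative of $\cE$ supported in $[-vn,vn)$. Removing the two bonds at $\pm vn$ from $\varrho$ costs $O(1)$, and the outer regions then drop out. Proposition \ref{pmf} and \eqref{XN} give the formula, with the normalization of $\varrho$ supplying the constants in $\mathfrak i_\beta$.

Up to $O(1)$ and a constant independent of $\lambda$, the exponent in Proposition \ref{porder} is
$-\frac12(\beta_l+\beta_r)H+(\beta_l-\beta_r-\lambda)E+\lambda\tau_n(E)$.
The matrices $H$ and $E$ are real. Applying $\tau_{-n}$ and complex conjugation exchanges the coefficients of $E$ and $\tau_n(E)$, which proves the fluctuation relation.
\end{proof}

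\section{Universality and scaling limit}\label{suni}

\subsection{The pressure of the local charges}

From now on $f$ is a single function, and $\pp(f)=\max_\rho(\fs(\rho)-\int f\rho_k)$.

\begin{propo}\label{ptba}
Let $f$ be $s$ times a real polynomial in $\tanh\pi u$. Then $\pp(f)=\int s\,\ell_k$, where
\begin{equation}\label{tba}
\ell_j=\log(1+\eta_j),\qquad\log\eta_j=-\delta_{jk}f+(\sS\ell)_j,\qquad\sup_{j,u}|\ell_j(u)-2\log(j+1)|<\infty .
\end{equation}
\end{propo}

\begin{proof}
Write $f(u)=\mathsf D\,s(z-u)$, where $\mathsf D$ is a real linear combination of $z$-derivatives at $z=0$. By \eqref{XN}, $Q_I:=\mathsf DX_{k,I}=|I|\int fa_k-N_{k,I}(f)$.

We first check that $Q_I$ has finite range. By \eqref{cocycle}, $W_{k,I}$ is the sum over $x$ of $M_{[p,x)}W_xM_{[p,x)}^{-1}$. Conjugation by one further $L_y(z)$ fixes the part of an operator that is trivial on the auxiliary space. At $z=0$ it is a flip, and makes the whole operator trivial there. So the nontrivial part is $O(z^m)$ after $m$ conjugations. Hence $Q_I$ is a translation-invariant hamiltonian of finite range, up to a boundary term.

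Now insert between two sites of $M_{k,I}(z)$ an invertible analytic matrix $\cR(z)$, acting on the auxiliary space and on an extra space. The same construction gives an operator $Q_I^\cR$. It differs from $Q_I$ by a fixed operator supported near the insertion. Put
\[
\chi(\cR)=\lim_{I\uparrow\mathbb Z}\ \Tr e^{Q_I^\cR}\big/\Tr e^{Q_I}.
\]
We use Araki's results on finite-range chains \cite{Araki}. The Gibbs state is unique, hence continuous in the interaction, and it is clustering. The operators $e^{Q_I^\cR}e^{-Q_I}$ converge in norm to quasi-local operators, locally uniformly in all parameters. So $\chi$ exists, depends continuously on $\mathsf D$ and analytically on $\cR$, and factorizes for two insertions that are moved far apart.

Let $t_j(u)=\chi(\sR(\cdot-u))$, with extra space $V_j$ and $|\im u|<1$. By the Yang--Baxter equation, moving this insertion by one site conjugates $Q_I^\cR$ by $\sR(u)$ and does not change the trace. So $\chi$ factorizes for two adjacent insertions of this kind as well. It is also additive over the diagonal blocks of a triangular $\cR$. Lemma \ref{lfus} for one site therefore gives
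\begin{equation}\label{Tsys}
t_j(u+\tfrac i2)\,t_j(u-\tfrac i2)=e^{\psi_j(u)}+t_{j+1}(u)\,t_{j-1}(u),\qquad\psi_j(u)=\mathsf D\,a_j(z-u),\qquad t_0=1 .
\end{equation}

For real $u$, $Q_I^\cR-Q_I$ is self-adjoint and bounded uniformly in $j$ and $u$. So $t_j>0$, and $\log t_j-\log(j+1)$ is uniformly bounded. By \eqref{Tsys}, $t_j$ has no zero on the lines $\im u=\pm\frac12$. It tends to $j+1$ at both ends of the strip between them. All this holds uniformly as $\mathsf D$ is scaled down to $0$, where $t_j\equiv j+1$. By the argument principle, $t_j$ has no zero in the strip.

Put $\eta_j=e^{-\psi_j}t_{j+1}t_{j-1}$. Then $\log t_j=s*(\ell_j+\psi_j)$. Since $\psi_j=\delta_{jk}f+(\sS\psi)_j$, this gives \eqref{tba}. Finally, the insertion that defines $t_k(0)$ is just one more site of the chain. Hence $\pp(f)+\int fa_k=\log t_k(0)=\int s\ell_k+\int fa_k$.
\end{proof}

\begin{propo}\label{pchiral}
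Let $b$ be a continuous positive function on $[-\infty,\infty]$. As $T\to0$,
\[
\pp\Big(\frac{\pi sb}T\Big)=\frac{cT}6\Big(\frac1{b(+\infty)}+\frac1{b(-\infty)}\Big)+o(T),\qquad c=\frac{3k}{k+2}.
\]
\end{propo}

\begin{proof}
As $\pp$ is monotone, we may assume that $b$ is a polynomial in $\tanh\pi u$. Lemma \ref{lseq}, applied to $\sup_u(\ell_j-\bar\ell_j)_+$ for two solutions of \eqref{tba}, shows that the solution is unique and decreases when $f$ increases. This holds for arbitrary $f$, including $f=+\infty$. For $f=0$ the solution is $\ell_j^+=2\log(j+1)$. For $f=+\infty$ it is
\[
\ell_j^-=2\log\frac{\sin\frac{\pi(j+1)}{k+2}}{\sin\frac\pi{k+2}}\quad(j\leq k),\qquad\ell_j^-=2\log(j-k+1)\quad(j\geq k).
\]
For $f\geq0$ we thus have $\ell^-\leq\ell\leq\ell^+$ and $\ell_k\leq Ce^{-f}$.

Shift $u$ by $\pi^{-1}\log(\pi b(+\infty)/T)$. Then $f=\pi sb/T$ converges locally uniformly to $e^{-\pi u}$. By equicontinuity and uniqueness, $\ell$ converges to the solution with $f=e^{-\pi u}$, which we denote by $\ell$ from now on. By dominated convergence, the half line $u>0$ contributes $\frac T{\pi b(+\infty)}\int e^{-\pi u}\ell_k\,du+o(T)$ to $\pp$. The half line $u<0$ is treated in the same way. It remains to show that $\int e^{-\pi u}\ell_k\,du=\pi c/6$.

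By comparison with its translates, $\ell_j$ is nondecreasing. Its limits solve \eqref{tba} with $f=+\infty$ and $f=0$, so it goes from $\ell_j^-$ to $\ell_j^+$. Consider
\[
\sum_{j=1}^m\int\big(\ell_j\,(\log\eta_j)'-\ell_j'\,\log\eta_j\big)\,du .
\]
Insert \eqref{tba}. The convolution terms cancel in pairs, except for those that couple $m$ and $m+1$, which are $O(m^{-1}\log m)$. The source term gives $2\pi\int e^{-\pi u}\ell_k\,du$. On the other hand, the $j$-th integral equals $2\mathsf L(e^{-\ell_j^-})-2\mathsf L(e^{-\ell_j^+})$, where $\mathsf L$ is the Rogers dilogarithm. As $m\to\infty$ the sum telescopes to
\[
2\sum_{j=1}^k\mathsf L\bigg(\frac{\sin^2\frac\pi{k+2}}{\sin^2\frac{\pi(j+1)}{k+2}}\bigg)=\frac{\pi^2}3\cdot\frac{3k}{k+2}.
\]
This last equality is the Kirillov--Reshetikhin identity \cite{KR,Kir}.
\end{proof}

\subsection{Right- and left-movers}

The maximizing profile in Theorem \ref{tvar} is not known explicitly. We therefore need chiral propagation for every profile of low energy, however irregular. Since $\partial_xZ_k(x,0,u)\geq s(u)$, Lemma \ref{lfix} gives a unique point $x(u)\in[-v,v]$ with $Z_k(x(u),0,u)=Z_k(0,1,u)$. It is the starting point of the characteristic that reaches the origin at time $1$, and
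\begin{equation}\label{foot}
\cE(\rho)=\pi\int du\,s(u)\int_{x(u)}^0\rho_k(x,u)\,dx .
\end{equation}

\begin{lemma}\label{llow}
Consider profiles with $\int_{-v}^ve(\rho(x))\,dx\leq C_0T^2$, and put $m_j(u)=\int_{-v}^v\rho_j(x,u)\,dx$. As $T\to0$, uniformly in the profile and in $u$,
\[
\|m_k\|_1=O(T),\qquad|x(u)+v\sgn u|\leq Cs(u)^2+\frac{o(T)}{s(u)} .
\]
\end{lemma}

\begin{proof}
It suffices to argue along an arbitrary sequence of profiles with $T\to0$. By \eqref{dens}, $m_j\leq2v\delta_{jk}s+(\sS m)_j$. For $j=k$ we use this only where $s\leq T$, and the energy bound where $s>T$. This gives $\|m_j\|_1\leq CT\delta_{jk}+\frac12(\|m_{j-1}\|_1+\|m_{j+1}\|_1)$. By Lemma \ref{lseq}, $\sup_j\|m_j\|_1=O(T)$.

Let $\alpha_j=\sup_r\limsup_{T\to0}T^{-1}\int_{-r}^rm_j$. The energy bound gives $\alpha_k=0$. For $j\neq k$, the integrability of $s$ gives $\alpha_j\leq\frac12(\alpha_{j-1}+\alpha_{j+1})$. So all $\alpha_j$ vanish, and $\int sm_j=o(T)$ for each $j$.

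Let $N,Z$ be the height fields at $(x,t)=(0,1)$. Let $\bar N,\bar Z$ be the fields at $(-v\sgn u,0)$. Both pairs are related by the same functions $G_{j,u}$, and
\begin{equation}\label{Zdiff}
Z_j-\bar Z_j=\delta_{jk}\,v\,s\,(\sgn u-\tanh\pi u)+\big(\sS(N-\bar N)\big)_j+\epsilon_j .
\end{equation}
The first term is $O(s^3)$. The error $\epsilon_j$ comes from commuting the convolution with the indicator functions of the half lines. Its $L^1$ and $L^\infty$ norms are at most $C\int s(m_{j-1}+m_{j+1})=o(T)$.

We have $|N_j-\bar N_j|\leq\min(m_j,|Z_j-\bar Z_j|)$. By H\"older's inequality,
\[
\int\min(m_k,s^3)\leq\int(sm_k)^{2/3}s^{1/3}=O(T^{4/3}).
\]
So the numbers $\limsup T^{-1}\|N_j-\bar N_j\|_1$ satisfy Lemma \ref{lseq} with $r=0$, and they vanish. Now \eqref{Zdiff} gives $|Z_k-\bar Z_k|\leq Cs^3+o(T)$ pointwise. Divide by $\partial_xZ_k\geq s$.
\end{proof}

\begin{proof}[Proof of \eqref{univ}]
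Let $-b_r<\mu<b_l$. Let $b_*>0$ and $b^*$ be the smallest and the largest of $b_l$, $b_l-\mu$, $b_r$, $b_r+\mu$. For a weight $b(x,u)$ with values in $[b_*,b^*]$, put
\[
\Phi_b(\rho)=\int_{-v}^v\Big(\fs(\rho(x))-\frac\pi T\int s(u)\,b(x,u)\,\rho_k(x,u)\,du\Big)dx .
\]
By Theorem \ref{tvar} and \eqref{foot},
\begin{equation}\label{Fphi}
F\Big(\frac\mu T;\frac{b_l}T,\frac{b_r}T\Big)=\max_\rho\Phi_{b_\rho}(\rho)-v\,\pp\Big(\frac{\pi sb_l}T\Big)-v\,\pp\Big(\frac{\pi sb_r}T\Big).
\end{equation}
Here $b_\rho=b_l-\mu\mathbf 1_{x>x(u)}$ for $x<0$, and $b_\rho=b_r+\mu\mathbf 1_{x<x(u)}$ for $x>0$.

For any weight, Proposition \ref{pchiral} gives $\Phi_b(\rho)\leq CT-\frac{b_*}{2T}\int e(\rho(x))dx$, while the constant profile that is optimal for $b^*$ has $\Phi_b\geq0$. So in \eqref{Fphi}, and for any fixed weight, we may restrict the maximum to profiles with energy at most $C_0T^2$.

Let $b_0$ be the weight obtained by setting $x(u)=-v\sgn u$. Fix a small $\delta>0$. By Lemma \ref{llow}, for small $T$ we have $b_\rho=b_0$ whenever $|x|\leq v-\delta$ and $\delta T\leq s(u)\leq\delta$. Changing the weight where $s(u)<\delta T$ changes $\Phi$ by $O(\delta\|m_k\|_1)=O(\delta T)$.

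Choose weights $b^-\leq b_0\leq b^+$, piecewise constant in $x$ and continuous in $u$, as follows. They equal $b_*$ and $b^*$ respectively if $|x|>v-\delta$ or $s(u)>\delta$. They both equal $b_0$ if $|x|\leq v-\delta$ and $|u|$ is large. Then
\[
\max\Phi_{b^+}-C\delta T\leq\max_\rho\Phi_{b_\rho}(\rho)\leq\max\Phi_{b^-}+C\delta T .
\]
Now $\max\Phi_{b^\pm}=\int_{-v}^v\pp(\pi s\,b^\pm(x,\cdot)/T)\,dx$. By Proposition \ref{pchiral}, both maxima equal
\[
\frac{vcT}6\Big(\frac1{b_l-\mu}+\frac1{b_l}+\frac1{b_r}+\frac1{b_r+\mu}\Big)+O(\delta T)+o(T).
\]
The two pressures in \eqref{Fphi} subtract $\frac{vcT}6\big(\frac2{b_l}+\frac2{b_r}\big)+o(T)$. Since $v/6=\pi/12$, letting $T\to0$ and then $\delta\to0$ gives \eqref{univ}.

The function $F$ is convex and vanishes at $0$, and $F_{\rm cft}$ diverges at $\mu=b_l$ and $\mu=-b_r$. So the limit is $+\infty$ for all other $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cldp}]
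At fixed $T$, the convex functions $t^{-1}\log\cZ_t$ converge locally uniformly. Let $T_m\to0$, and let $t_m\to\infty$ sufficiently fast. Then $(t_mT_m)^{-1}\log\cZ_{t_m}(\mu/T_m)$ converges for every $\mu$ to the limit in Theorem \ref{tmain}. This limit is lower semicontinuous, steep, and differentiable on its domain. The G\"artner--Ellis theorem \cite{DZ} gives a large deviation principle with speed $t_mT_m$ and rate $I_{\rm cft}$, which is finite and continuous. The times $t_m$ can be chosen to realize either the upper or the lower limit.
\end{proof}

\section{Conclusion and discussion}

For the Heisenberg chain and its integrable versions of higher spin, the conformal large deviation function is the exact low-temperature limit of the microscopic one, with the infinite-time limit taken first. By convexity, the same is true of the mean current $\frac{\pi c}{12}(\beta_l^{-2}-\beta_r^{-2})$. At higher temperatures the statistics is still governed by a classical variational principle, in which quantum mechanics enters only through the entropy and the Euler equation. Proposition \ref{porder} also shows that the order of the exponentials in the generating function, which encodes the two-time protocol, has no effect on the large deviation function.

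Some questions are not settled here. We have not identified $\fs$ with the Yang--Yang entropy, since the pressure of the local charges was enough. We have not shown that $F$ is smooth, so our results concern the generating function and the probabilities of rare events, and not the higher cumulants one by one. We say nothing about spin transfer, or about the convergence of general local observables to a steady state. Integrability is used throughout. For a non-integrable chain one expects \eqref{Fcft} only on an intermediate time scale \cite{BD}, and proving this remains open.

\begin{thebibliography}{99}\small

\bibitem{Aff} I. Affleck, ``Universal term in the free energy at a critical point and the conformal anomaly'', Phys. Rev. Lett. 56 (1986) 746.
\bibitem{AN} A. Aggarwal and M. Nicoletti, ``Hydrodynamic limit of the Toda lattice'', arXiv:2611.23805.
\bibitem{Araki} H. Araki, ``Gibbs states of a one dimensional quantum lattice'', Commun. Math. Phys. 14 (1969) 120.
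\bibitem{Bab} H. M. Babujian, ``Exact solution of the isotropic Heisenberg chain with arbitrary spins: thermodynamics of the model'', Nucl. Phys. B 215 (1983) 317.
\bibitem{Beck} L. Beckemeyer, M. Kraft, M. Kempa, D. Schuricht and R. Steinigeweg, ``Quantum typicality approach to energy flow between two spin-chain domains at different temperatures'', arXiv:2507.23439.
\bibitem{BD11} D. Bernard and B. Doyon, ``Energy flow in non-equilibrium conformal field theory'', J. Phys. A 45 (2012) 362001.
\bibitem{BD} D. Bernard and B. Doyon, ``Non-equilibrium steady states in conformal field theory'', Ann. Henri Poincar\'e 16 (2015) 113.
\bibitem{BCDF} B. Bertini, M. Collura, J. De Nardis and M. Fagotti, ``Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents'', Phys. Rev. Lett. 117 (2016) 207201.
\bibitem{BP} B. Bertini and L. Piroli, ``Low-temperature transport in out-of-equilibrium XXZ chains'', arXiv:1711.00519.
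\bibitem{BDS} C. Boldrighini, R. L. Dobrushin and Yu. M. Sukhov, ``One-dimensional hard rod caricature of hydrodynamics'', J. Stat. Phys. 31 (1983) 577.
\bibitem{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, Springer, 1997, Section 6.2.
\bibitem{CDY} O. A. Castro-Alvaredo, B. Doyon and T. Yoshimura, ``Emergent hydrodynamics in integrable quantum systems out of equilibrium'', Phys. Rev. X 6 (2016) 041065.
\bibitem{CSh} E. U. Condon and G. H. Shortley, \emph{The Theory of Atomic Spectra}, Cambridge University Press, 1935, Chapter III.
\bibitem{CS} D. A. Croydon and M. Sasada, ``Generalized hydrodynamic limit for the box-ball system'', Commun. Math. Phys. 383 (2021) 427.
\bibitem{DVBD} A. De Luca, J. Viti, D. Bernard and B. Doyon, ``Nonequilibrium thermal transport in the quantum Ising chain'', Phys. Rev. B 88 (2013) 134301.
\bibitem{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, Springer, 1998, Theorem 2.3.6.
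\bibitem{DH} B. Doyon and F. H\"ubner, ``Towards an ab initio derivation of generalised hydrodynamics from a gas of interacting wave packets'', arXiv:2307.09307.
\bibitem{BMFT} B. Doyon, G. Perfetto, T. Sasamoto and T. Yoshimura, ``Ballistic macroscopic fluctuation theory'', SciPost Phys. 15 (2023) 136.
\bibitem{DSY} B. Doyon, H. Spohn and T. Yoshimura, ``A geometric viewpoint on generalized hydrodynamics'', Nucl. Phys. B 926 (2018) 570.
\bibitem{GK} K. Gaw\c{e}dzki and K. K. Kozlowski, ``Full counting statistics of energy transfers in inhomogeneous nonequilibrium states of (1+1)D CFT'', Commun. Math. Phys. 377 (2020) 1227.
\bibitem{HD} F. H\"ubner and B. Doyon, ``Existence and uniqueness of solutions to the generalized hydrodynamics equation'', arXiv:2411.04922.
\bibitem{IMP} E. Ilievski, M. Medenjak and T. Prosen, ``Quasilocal conserved operators in the isotropic Heisenberg spin-1/2 chain'', Phys. Rev. Lett. 115 (2015) 120601.
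\bibitem{IQDB} E. Ilievski, E. Quinn, J. De Nardis and M. Brockmann, ``String-charge duality in integrable lattice models'', J. Stat. Mech. (2016) 063101.
\bibitem{JOPP} V. Jak\v si\'c, Y. Ogata, Y. Pautrat and C.-A. Pillet, ``Entropic fluctuations in quantum statistical mechanics. An introduction'', arXiv:1106.3786.
\bibitem{KIM} C. Karrasch, R. Ilan and J. E. Moore, ``Nonequilibrium thermal transport and its relation to linear response'', arXiv:1211.2236.
\bibitem{Kir} A. N. Kirillov, ``Dilogarithm identities'', Prog. Theor. Phys. Suppl. 118 (1995) 61.
\bibitem{KR} A. N. Kirillov and N. Yu. Reshetikhin, ``Exact solution of the integrable XXZ Heisenberg model with arbitrary spin I, II'', J. Phys. A 20 (1987) 1565, 1587.
\bibitem{Klu} A. Kl\"umper, ``Free energy and correlation lengths of quantum chains related to restricted solid-on-solid lattice models'', Ann. Physik 1 (1992) 540.
\bibitem{KRS} P. P. Kulish, N. Yu. Reshetikhin and E. K. Sklyanin, ``Yang--Baxter equation and representation theory I'', Lett. Math. Phys. 5 (1981) 393.
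\bibitem{LR} E. H. Lieb and D. W. Robinson, ``The finite group velocity of quantum spin systems'', Commun. Math. Phys. 28 (1972) 251.
\bibitem{MBHD} J. Myers, M. J. Bhaseen, R. J. Harris and B. Doyon, ``Transport fluctuations in integrable models out of equilibrium'', SciPost Phys. 8 (2020) 007.
\bibitem{PP} D. P\'erez-Garc\'{\i}a and A. P\'erez-Hern\'andez, ``Locality estimates for complex time evolution in 1D'', Commun. Math. Phys. 399 (2023) 929.
\bibitem{PRV} D. Petz, G. A. Raggio and A. Verbeure, ``Asymptotics of Varadhan-type and the Gibbs variational principle'', Commun. Math. Phys. 121 (1989) 271.
\bibitem{SD} K. Saito and A. Dhar, ``Fluctuation theorem in quantum heat conduction'', Phys. Rev. Lett. 99 (2007) 180601.
\bibitem{Suth} B. Sutherland, ``Two-dimensional hydrogen bonded crystals without the ice rule'', J. Math. Phys. 11 (1970) 3183.
\bibitem{Suz} J. Suzuki, ``Spinons in magnetic chains of arbitrary spins at finite temperatures'', J. Phys. A 32 (1999) 2341.
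\bibitem{Takh} L. A. Takhtajan, ``The picture of low-lying excitations in the isotropic Heisenberg chain of arbitrary spins'', Phys. Lett. A 87 (1982) 479.

\end{thebibliography}
\end{document}
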